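\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Inv}{\operatorname{Inv}}

\title{Convoys and the one force--one solution principle for the ASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the solutions of the asymmetric simple exclusion process (ASEP) that exist for all real times under a given realization of the clocks. We prove that, almost surely and for all densities at once, such a solution is determined by its density unless that density belongs to a convoy of the backward speed process, which we construct. At the density of a convoy, the solutions form a chain indexed by $\Z\cup\{\pm\infty\}$. These solutions are the almost sure local limits of arbitrary initial data, wherever the hydrodynamic limit is continuous. We further show that the particles inside a convoy are arranged according to the Mallows measure. The results hold for every $q\in[0,1)$. The proofs combine a comparison principle for colorings with the fact that a convoy has of order $\sqrt n$ members among $n$ sites.
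\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
The ASEP can be run from all initial conditions simultaneously, using one family of Poisson clocks. Seen in this way, it is a discrete Burgers equation with random forcing. A basic question about such an equation is what it remembers of the remote past. The expected answer is the \emph{one force--one solution principle}: given the noise, exactly one solution with a prescribed density has existed for all time, and it attracts all initial data with that density.

A seemingly different object is the ASEP speed process \cite{AAV,ACG}. In the multi-species ASEP every particle has a uniformly distributed asymptotic speed, and yet it shares this speed with infinitely many others, which form its \emph{convoy}. Tian \cite{Ti} showed that a convoy contains on average of order $\sqrt n$ out of $n$ consecutive particles, and pointed to the relation between convoys and Busemann functions of the directed landscape.

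In this work we show that convoys are precisely the failure of the one force--one solution principle, and we describe the failure completely. We first construct a backward speed process as an almost sure limit (Theorem \ref{thm.speed}). We then list all eternal solutions that have a density (Theorem \ref{thm.class}) and identify the initial data that they attract (Theorem \ref{thm.attract}). The key step is that a convoy forgets its own internal arrangement (Theorem \ref{thm.mallows}). This happens because a convoy is too sparse to sustain a current of labels.

\subsection{Definitions and main results}
Throughout the paper $q\in[0,1)$ is fixed and $\kappa=1-q$.

\begin{definition}
Each edge $\{x,x+1\}$ of $\Z$ carries an independent Poisson process of rate $1+q$ on $\R$, whose points are called clocks. Independently, each clock is a right clock with probability $1/(1+q)$ and a left clock otherwise.

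A coloring is a map from $\Z$ to a totally ordered set. Smaller colors are called stronger. A right clock rearranges the two colors on its edge so that the stronger one is on the right. A left clock puts the stronger one on the left. We write $\Phi_{s,t}\alpha$ for the result of applying the clocks in $(s,t]$ to the coloring $\alpha$.
\end{definition}

A configuration $\eta\in\{0,1\}^\Z$ evolves as the coloring $1-\eta$. This is the ASEP with rates $1$ and $q$ under the basic coupling. A total order on $\Z$ evolves as an injective coloring.

\begin{remark}\label{rem.blocks}
Almost surely, for every bounded time interval, the edges without a clock cut $\Z$ into finite blocks. Hence $\Phi_{s,t}$ is defined for all colorings at once, and it permutes the colors within each block.
\end{remark}

Let $Y_{s,t}=\Phi_{s,t}\mathrm{id}$ be the multi-species ASEP started at time $s$, and let $X_y(T)$ be the position of color $y$ in $Y_{0,T}$. By \cite{ACG}, the limits $U_y=\lim_{T\to\infty}X_y(T)/(\kappa T)$ exist almost surely. They form the \emph{speed process}. Our first theorem fixes a site instead of a particle, and sends the starting time to $-\infty$.

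\begin{theorem}\label{thm.speed}
Almost surely, the following holds for all $t\in\R$.
\begin{enumerate}
\item For every $x\in\Z$ the limit
\[
W_t(x)=\lim_{T\to\infty}\frac12\Big(1+\frac{Y_{t-T,t}(x)}{\kappa T}\Big)
\]
exists and lies in $(0,1)$. Moreover, $W_t=\Phi_{s,t}W_s$ for $s<t$.
\item For $x\ne x'$, the sign of $Y_{s,t}(x)-Y_{s,t}(x')$ is eventually constant as $s\to-\infty$. Write $x\prec_t x'$ if it is eventually negative. Then $\prec_t$ is a total order, and ${\prec_t}=\Phi_{s,t}{\prec_s}$ for $s<t$.
\end{enumerate}
For each fixed $t$, the sequence $2W_t-1$ has the law of the speed process.
\end{theorem}

We call $W$ the \emph{backward speed process}. Its \emph{convoys} are the nonempty level sets of $W_t$. The set $\Xi$ of values of $W_t$ does not depend on $t$. It is countable and dense in $[0,1]$, and $\PP(\rho\in\Xi)=0$ for each fixed $\rho$. We put
\[
\eta^{\rho-}_t=\1\{W_t<\rho\},\qquad \eta^{\rho+}_t=\1\{W_t\le\rho\}.
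\]
These coincide if $\rho\notin\Xi$. If $\rho\in\Xi$, they differ exactly on a convoy.

\begin{definition}
An eternal solution is a family of configurations $(\eta_t)_{t\in\R}$ with $\eta_t=\Phi_{s,t}\eta_s$ for all $s<t$. Its left and right densities at time $t$ are
\[
\rho_-=\lim_{n\to\infty}\frac1n\sum_{x=1}^n\eta_t(-x),\qquad
\rho_+=\lim_{n\to\infty}\frac1n\sum_{x=1}^n\eta_t(x),
\]
if these limits exist. It has density $\rho$ if $\rho_-=\rho_+=\rho$. It is a cut if, for every $t$, its particles form an initial segment of the order $\prec_t$.
\end{definition}

No stationarity, measurability or adaptedness is required of an eternal solution. The following classification is our main result.

\begin{theorem}\label{thm.class}
Almost surely, the following statements hold simultaneously for all eternal solutions and all densities.
\begin{enumerate}
\item Every eternal solution $\eta$ has left and right densities. They do not depend on $t$, and they satisfy
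\[
\rho_-\le\rho_+,\qquad \eta^{\rho_--}\le\eta\le\eta^{\rho_++}.
\]
For every $t$ there are initial segments $I_t(x)$ of $\prec_t$, nondecreasing in $x$, such that $\eta_t(x)=\1\{x\in I_t(x)\}$.
\item An eternal solution has a density if and only if it is a cut.
\item If $\rho\in[0,1]\setminus\Xi$, then $\eta^{\rho+}$ is the only eternal solution of density $\rho$.
\item If $\rho\in\Xi$, then the eternal solutions of density $\rho$ form a chain
\[
\eta^{\rho-}\le\dots\le\eta^{\rho,-1}\le\eta^{\rho,0}\le\eta^{\rho,1}\le\dots\le\eta^{\rho+}.
\]
At every time, $\eta^{\rho,k}$ and $\eta^{\rho,k+1}$ differ at exactly one site, and $\eta^{\rho,k}$ agrees with $\eta^{\rho-}$ far to the left and with $\eta^{\rho+}$ far to the right.
\end{enumerate}
\end{theorem}

Thus the additional solutions at the density of a convoy are shocks of zero macroscopic strength, one for each member of the convoy.

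We turn to attraction. A \emph{height function} of $\eta$ is a function $h:\Z\to\Z$ with $h(x)-h(x-1)=2\eta(x)-1$. Let
\[
g(z)=\begin{cases}-\dfrac{\kappa^2+z^2}{2\kappa},&|z|\le\kappa,\\[2mm]-|z|,&|z|>\kappa.\end{cases}
\]
For a $1$-Lipschitz function $f$ on $\R$, set
\begin{equation}\label{eq.F}
F(z)=\sup_{u\in\R}\big(f(u)+g(z-u)\big),\qquad r_\pm=\frac{1+F'(0\pm)}2 .
\end{equation}
The function $F(z)+z^2/(2\kappa)$ is convex, so the one-sided derivatives exist and $r_-\le r_+$. These are the densities of the entropy solution of the Burgers equation at time one, on the two sides of the origin.

\begin{theorem}\label{thm.attract}
Almost surely, the following holds for all sequences $T_n\to\infty$ and all configurations $\zeta_n$, which may depend on the clocks. Suppose that $\zeta_n$ has a height function $f_n$ with $f_n(\lfloor T_nu\rfloor)/T_n\to f(u)$ for every $u\in\R$. Then every subsequential limit $\eta$ of $(\Phi_{-T_n,t}\zeta_n)_t$ is an eternal solution with
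\[
\eta^{r_--}\le\eta\le\eta^{r_++}.
\]
Suppose in addition that $r_-=r_+=\rho$.
\begin{enumerate}
\item If $\rho\notin\Xi$, then on every bounded space-time window, $\Phi_{-T_n,t}\zeta_n=\eta^{\rho+}_t$ for all large $n$.
\item If $\rho\in\Xi$, then every subsequential limit is one of the solutions in Theorem \ref{thm.class}(4). Each of them arises from suitable data with $f(u)=(2\rho-1)u$.
\end{enumerate}
\end{theorem}

Finally, we identify the law of $\prec_t$. By definition, $W_t(x)<W_t(x')$ implies $x\prec_tx'$, so only the order inside each convoy is in question.

\begin{definition}
The Mallows order on a finite set $C\subset\Z$ is the random total order $\prec$ with probability proportional to $q^{\#\{x<x'\,:\,x\prec x'\}}$, where $0^0=1$. Its restriction to consecutive elements of $C$ is again a Mallows order. This consistency defines the Mallows order on every subset of $\Z$; see \cite{GO}.
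\end{definition}

\begin{theorem}\label{thm.mallows}
Given $W_0$, the restrictions of $\prec_0$ to the convoys are independent Mallows orders.
\end{theorem}

This has a consequence for the original process, run forward in time.

\begin{corollary}\label{cor.forward}
Fix $n$. As $T\to\infty$, the relative order of $X_1(T),\dots,X_n(T)$ converges in distribution, jointly with the speed process. In the limit, particles with different speeds are ordered by their speeds. Given the speeds, the groups of particles with equal speed are arranged independently. The probability of an arrangement is proportional to $q^m$, where $m$ is the number of pairs in the group that are in their initial order.
\end{corollary}

\begin{remark}
Eternal solutions with $\rho_-<\rho_+$ exist; the stationary process of a blocking measure is an example. For these we prove only the description in Theorem \ref{thm.class}(1), and we do not give a complete list.
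\end{remark}

\subsection{Related work}
The speed process and its convoys were introduced by Amir, Angel and Valk\'o \cite{AAV}. For $q>0$ the speeds were shown to exist by Aggarwal, Corwin and Ghosal \cite{ACG}. Martin \cite{Ma} described the convoy through a queue, and Tian \cite{Ti} used this queue to study its size. Recent extensions concern other initial data \cite{BD} and the half-line \cite{BT}. Theorem \ref{thm.speed} is not a restatement of \cite{ACG}. The color--position symmetry relates the forward and backward pictures at one fixed time, and for $q>0$ it does not transfer almost sure limits.

For the ASEP, Liggett \cite{Li} classified the invariant measures, and Bahadoran and Mountford \cite{BM} proved local equilibrium from general initial data. These are statements about distributions. Theorems \ref{thm.class} and \ref{thm.attract} are pathwise statements, valid for all densities and all initial data on a single event of probability one. The exceptional set $\Xi$ is invisible at any fixed density.

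The one force--one solution principle was proved for the randomly forced Burgers equation on the circle in \cite{EKMS}, and on the line, for a fixed mean velocity, in \cite{BCK}. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS2} proved it for the KPZ equation, outside a random countable set of slopes. This set is nonempty by \cite{GRSS}. The exceptional slopes are well understood in models given by a variational formula. For exponential last passage percolation see \cite{Co,JRS1}. For the directed landscape they were identified in \cite{BSS}, and Bhattacharjee, Busani and Sorensen \cite{BBS} classified the eternal solutions with such a slope, using Busani's theorem \cite{Bu} that no three geodesics in one direction are mutually non-coalescing. Theorem \ref{thm.class}(4) is the ASEP counterpart of that classification. For $q>0$ the basic coupling has no geodesics, so those arguments are not available. To our knowledge, no such classification was known for the ASEP.

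Several ideas that we use are due to others. Lemma \ref{lem.nest} is a form of the classical fact that discrepancies of opposite sign cannot pass each other \cite{Li}. We use it in the manner of monotone coupling from the past \cite{PW}. Comparing the rate of exchanges with the speeds goes back to the overtaking theorem of \cite{AAV}, from which Coupier \cite{Co} deduced his theorem on geodesics. The comparison with a blocking measure in Section \ref{sec.hopf} is standard; see \cite{FKS}.

The paper is organized as follows. Section \ref{sec.martin} recalls what we need about the speed process. Section \ref{sec.coupling} establishes the comparison principle and proves Theorem \ref{thm.speed}. Section \ref{sec.inside} treats the order inside a convoy. Section \ref{sec.class} proves Theorems \ref{thm.class} and \ref{thm.attract}. Section \ref{sec.hopf} contains the proof of a hydrodynamic estimate used earlier. The letter $C$ denotes constants that depend only on $q$.

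\section{Martin's construction and the size of a convoy}\label{sec.martin}
We need two known results. The first is the color--position symmetry.

\begin{theorem}[\cite{AAV}, Theorem 1.4]\label{thm.symmetry}
For each $T>0$, the permutations $(Y_{0,T}(x))_{x\in\Z}$ and $(X_x(T))_{x\in\Z}$ have the same law.
\end{theorem}

The second describes the convoy $\mathcal C_0=\{y:U_y=U_0\}$. Given $U_0$, let $c=(1-U_0^2)/4$, and consider the following queue. Its initial length has the law
\[
\PP(Q_1=k)=q^k\prod_{j>k}(1-q^j),\qquad k\ge0.
\]
At each step $i\ge1$, independently, there is an arrival with probability $c$, a service with probability $c$, and otherwise nothing. An arrival increases the length $Q_i$ by one. A service is unused with probability $q^{Q_i}$, and otherwise it decreases the length by one.

\begin{theorem}[\cite{Ma}; \cite{Ti}, Section 2]
Given $U_0$, the set $\mathcal C_0\cap\Z_{>0}$ has the law of the set of steps with an unused service.
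\end{theorem}

Tian determined the precise growth of $\E\#(\mathcal C_0\cap[1,n])$. We only need its order, and we include the short argument.

\begin{lemma}\label{lem.size}
We have $\E\#(\mathcal C_0\cap[1,n])\le C\sqrt n$. Almost surely, every convoy of $U$ is unbounded in both directions.
\end{lemma}

\begin{proof}
Let $P_n$ be the number of arrivals minus the number of services in the first $n$ steps. As in \cite[Section 3]{Ti}, the number of unused services in these steps equals $Q_{n+1}-Q_1-P_n$. We have
\[
\E[Q_{i+1}^2-Q_i^2\mid Q_i=k]\le2c+2ckq^k\le C.
\]
Hence $\E Q_{n+1}\le C\sqrt n$, and the first claim follows because $\E P_n=0$.

The number of unused services is at least $-Q_1-P_n$, and $\liminf P_n=-\infty$. So every convoy is unbounded to the right. Let every site send unit mass to the leftmost member of its convoy, if there is one. By translation invariance, the expected mass received by a site is at most one. A leftmost member would receive infinite mass, so there is none.
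\end{proof}

\section{Properties of the basic coupling and first applications}\label{sec.coupling}

\subsection{A comparison principle for colorings}
For colorings $\alpha$ and $\beta$, we write $\alpha\trianglelefteq\beta$ if there is no pair $x<x'$ with
\begin{equation}\label{eq.conflict}
\alpha(x)>\alpha(x')\qquad\text{and}\qquad\beta(x)<\beta(x').
\end{equation}
For injective colorings this says that $\Inv(\alpha)\subset\Inv(\beta)$, where $\Inv(\alpha)$ is the set of pairs $x<x'$ with $\alpha(x)>\alpha(x')$. Note that $\mathrm{id}\trianglelefteq\beta$ for every $\beta$.

\begin{lemma}\label{lem.nest}
If $\alpha\trianglelefteq\beta$, then $\Phi_{s,t}\alpha\trianglelefteq\Phi_{s,t}\beta$.
\end{lemma}

\begin{proof}
By Remark \ref{rem.blocks} it suffices to treat a single clock, on an edge $e$. Let $\alpha',\beta'$ be the new colorings. They are sorted in the same direction on $e$, so the pair $e$ does not satisfy \eqref{eq.conflict}. Pairs disjoint from $e$ are unaffected.

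Suppose that $x\notin e$ lies to the left of $z\in e$, and that $\alpha(x)>\alpha'(z)$ and $\beta(x)<\beta'(z)$. At $z$, either both colorings take the minimum of their two old values on $e$, or both take the maximum. In the first case let $z^*\in e$ minimize $\alpha$. In the second case let $z^*\in e$ maximize $\beta$. In both cases $\alpha(z^*)\le\alpha'(z)$ and $\beta(z^*)\ge\beta'(z)$. So the pair $x<z^*$ satisfied \eqref{eq.conflict} before the clock, a contradiction. If $x$ lies to the right of $e$, the same argument applies with the roles of $\alpha$ and $\beta$ exchanged.
\end{proof}

In terms of heights, a clock on $\{x,x+1\}$ replaces $h(x)$ by
\[
\max\{h(x-1),h(x+1)\}-1\qquad\text{or}\qquad\min\{h(x-1),h(x+1)\}+1,
\]
according to whether it is a right or a left clock. So the evolution of height functions is monotone and commutes with adding constants. Let $H(y,s;\cdot,t)$ be the evolution of the wedge $-|\cdot-y|$ from time $s$ to time $t$. It is a height function of the configuration $\1\{Y_{s,t}\le y\}$.

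\begin{lemma}\label{lem.wedge}
Let $\eta=\Phi_{s,t}\zeta$ for some configuration $\zeta$, and let $h$ be a height function of $\eta$.
\begin{enumerate}
\item If $x<x'$, $Y_{s,t}(x')<Y_{s,t}(x)$ and $\eta(x)=1$, then $\eta(x')=1$.
\item If $\eta(x)=1$ and $y\le Y_{s,t}(x)$, then $h-H(y,s;\cdot,t)$ is nondecreasing on $[x,\infty)$.
\item If $\eta(x)=0$ and $y\ge Y_{s,t}(x)$, then $h-H(y,s;\cdot,t)$ is nonincreasing on $(-\infty,x-1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\mathrm{id}\trianglelefteq1-\zeta$, Lemma \ref{lem.nest} gives $Y_{s,t}\trianglelefteq1-\eta$, which is (1). In the situation of (2), it follows that every site $x'>x$ with $Y_{s,t}(x')\le y$ is occupied in $\eta$. In the situation of (3), it follows that every site $x'<x$ with $Y_{s,t}(x')>y$ is empty in $\eta$. These are the claimed inequalities between the increments of $h$ and $H$.
\end{proof}

We also need the hydrodynamic limit, in a form that is uniform over initial data. Its proof is postponed to Section \ref{sec.hopf}.

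\begin{proposition}\label{prop.hopf}
Let $h^{f,T}$ be the evolution of the height function $f$ from time $-T$ to time $0$. Almost surely, as $T\to\infty$,
\[
\sup_f\ \max_{|x|\le T}\Big|h^{f,T}(x)-\max_{y\in\Z}\Big(f(y)+Tg\Big(\frac{x-y}T\Big)\Big)\Big|=o(T).
\]
\end{proposition}

Since $g$ is $1$-Lipschitz, the case of a wedge reads
\begin{equation}\label{eq.shape}
H(y,-T;x,0)=Tg\big((x-y)/T\big)+o(T),\qquad |x|\le T,\ y\in\Z .
\end{equation}
We will use that $g$ is continuously differentiable, with $g'(-u)=u/\kappa$ for $|u|\le\kappa$.

\subsection{The backward speed process}
\begin{proof}[Proof of Theorem \ref{thm.speed}]
We start with (2). For $s'<s\le t$ we have $\mathrm{id}\trianglelefteq Y_{s',s}$, and hence $\Inv(Y_{s,t})\subset\Inv(Y_{s',t})$. So the relative order of any two sites changes at most once as $s\to-\infty$. The limit is a total order. It evolves by $\Phi$, because the order on each finite block of Remark \ref{rem.blocks} is eventually constant.

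For (1), take first $t=0$. Fix a site $x$ and a rational $\rho\in(0,1)$. The Bernoulli$(\rho)$ product measure is invariant. By Kolmogorov's extension theorem, on a larger probability space there is therefore an eternal solution $\xi$ such that $\xi_0$ has this law. Write $y_T=Y_{-T,0}(x)$. We claim that almost surely
\begin{equation}\label{eq.dichotomy}
\begin{aligned}
\xi_0(x)=1\quad&\Longrightarrow\quad\limsup_{T\to\infty}y_T/T\le\kappa(2\rho-1),\\
\xi_0(x)=0\quad&\Longrightarrow\quad\liminf_{T\to\infty}y_T/T\ge\kappa(2\rho-1).
\end{aligned}
\end{equation}
Suppose that $\xi_0(x)=1$, and that $y_T\ge uT$ along a sequence $T\to\infty$, for some $u\in(-\kappa,\kappa)$. Apply Lemma \ref{lem.wedge}(2) with $y=\lfloor uT\rfloor$, and divide by $T$. By \eqref{eq.shape} and the law of large numbers for $\xi_0$, the function $z\mapsto(2\rho-1)z-g(z-u)$ is nondecreasing on $[0,1]$. Differentiating at $0$ gives $u\le\kappa(2\rho-1)$. This proves the first implication. The second follows in the same way from Lemma \ref{lem.wedge}(3).

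By \eqref{eq.dichotomy}, no number $\kappa(2\rho-1)$ with $\rho\in(0,1)$ rational lies strictly between the lower and the upper limit of $y_T/T$. Moreover, the upper limit is at most $\kappa(2\rho-1)$ with probability at least $\rho$, and the lower limit is at least $\kappa(2\rho-1)$ with probability at least $1-\rho$. It follows that the limit exists and that $W_0(x)$ is uniform on $(0,1)$. Using \eqref{eq.dichotomy} once more, we get
\begin{equation}\label{eq.bernoulli}
\1\{W_0\le\rho\}=\xi_0\qquad\text{almost surely.}
\end{equation}

By stationarity the limit exists at all integer times. Passing from time $s$ to time $t$ takes finitely many minima and maxima in each block, and these commute with the limit. Hence $W_t$ exists for all $t$, and $W_t=\Phi_{s,t}W_s$. Finally, by Theorem \ref{thm.symmetry}, the sequences $(Y_{t-T,t}(x)/\kappa T)_x$ and $(X_x(T)/\kappa T)_x$ have the same law. So do their limits $2W_t-1$ and $U$.
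\end{proof}

\begin{lemma}\label{lem.density}
Almost surely, the left and right densities of a configuration, when they exist, are preserved by every $\Phi_{s,t}$. For all $t$ and all $\rho\in[0,1]$, both $\eta_t^{\rho-}$ and $\eta_t^{\rho+}$ have left and right density $\rho$.
\end{lemma}

\begin{proof}
The number of particles in $[1,n]$ changes only at the clocks on the two boundary edges. In a bounded time interval there are almost surely $o(n)$ of these. This proves the first claim. The second holds for rational $\rho$ and integer $t$ by \eqref{eq.bernoulli}. It extends to all $t$ by the first claim, and to all $\rho$ by monotonicity.
\end{proof}

The properties of $\Xi$ stated in the introduction follow, since $\Phi_{s,t}$ only permutes the values of $W_s$ and each $W_t(x)$ is uniform.

\section{The order inside a convoy}\label{sec.inside}

\subsection{A convoy forgets its arrangement}
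A \emph{refinement} of $W_s$ is a total order on $\Z$ in which $x$ is stronger than $x'$ whenever $W_s(x)<W_s(x')$. The map $\Phi_{s,t}$ sends refinements of $W_s$ to refinements of $W_t$. The order $\prec_s$ is a refinement of $W_s$.

\begin{proposition}\label{prop.forget}
Let $\mathcal D_{n,T}$ be the event that some refinement $\beta$ of $W_{-T}$ has the property that $\Phi_{-T,0}\beta$ and $\prec_0$ differ on $[1,n]$. These events decrease in $T$, and there are constants $C_n=C_n(q)$ such that
\[
\PP(\mathcal D_{n,T})\le C_nT^{-1/2},\qquad T\ge1.
\]
Consequently, almost surely, for every $t$ and every finite interval $J$ the following holds for all sufficiently negative $s$: every refinement of $W_s$ evolves to an order that agrees with $\prec_t$ on $J$ at time $t$.
\end{proposition}

\begin{proof}
Let $A^s$ be the refinement of $W_s$ in which the left one of any two members of a convoy is stronger. Let $B^s$ be the refinement in which the right one is stronger. Write $A^s_t$ and $B^s_t$ for their evolutions. Every refinement $\beta$ satisfies $A^s\trianglelefteq\beta\trianglelefteq B^s$, so Lemma \ref{lem.nest} gives
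\begin{equation}\label{eq.sandwich}
\Inv(A^s_t)\subset\Inv(\Phi_{s,t}\beta)\subset\Inv(B^s_t).
\end{equation}
This applies in particular to $\beta={\prec_s}$. Hence $\mathcal D_{n,T}$ is the event that $A^{-T}_0$ and $B^{-T}_0$ differ on $[1,n]$. For $T'>T$, a refinement of $W_{-T'}$ evolves to a refinement of $W_{-T}$, so these events decrease in $T$.

\smallskip
\noindent\emph{Step 1: two neighboring sites.}
Put $d(T)=\PP(\mathcal D_{2,T})$. By stationarity we may start the orders at time $0$. For $\beta\in\{A,B\}$ let
\[
p_\beta(t)=\PP\big(W_t(0)=W_t(1)\text{ and site $0$ is stronger than site $1$ in }\beta^0_t\big).
\]
Let $\tau=\PP(W_t(0)=W_t(1))$, which does not depend on $t$. The two orders agree on pairs with different values of $W_t$. So \eqref{eq.sandwich} gives $d(t)=p_A(t)-p_B(t)$.

Think of $\beta^0_t$ as a system of particles with distinct colors. Call an exchange of two particles \emph{internal} if they belong to the same convoy. Give it the sign $+1$ if the stronger particle moves to the right, and $-1$ otherwise. Let $N_\beta$ be the signed number of internal exchanges across the edge $\{0,1\}$ during $(0,T]$. The pair $(W_t,\beta^0_t)$ is a function of the clocks up to time $t$. Therefore
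\[
\E N_\beta=\int_0^T\big(p_\beta(t)-q(\tau-p_\beta(t))\big)\,dt,
\]
and so
\begin{equation}\label{eq.flux}
\E N_A-\E N_B=(1+q)\int_0^Td(t)\,dt\ge T\,d(T).
\end{equation}

We now count the same exchanges in another way, by attributing each one to the initial site of its stronger particle. A particle jumps at rate at most $2(1+q)\le4$, so the number of its jumps is dominated by a Poisson variable $Z$ of mean $4T$. By translation invariance, $\E N_\beta$ equals the expected signed number of internal exchanges in which the particle from site $0$ is the stronger one.

The successive exchanges of two given particles alternate in sign. Hence the particle from site $x$ contributes at most $1$ in absolute value, and it contributes only if $W_0(x)=W_0(0)$. For the two particles to exchange at all, one of them must make at least $|x|/2$ jumps. By Theorem \ref{thm.speed} and Lemma \ref{lem.size},
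\[
|\E N_\beta|\le2\,\E\#(\mathcal C_0\cap[1,20T])+\sum_{|x|>20T}2\,\PP(Z\ge|x|/2)\le C\sqrt T.
\]
Here we used $\PP(Z\ge|x|/2)\le e^{7T-|x|/2}$. Together with \eqref{eq.flux}, this gives $d(T)\le CT^{-1/2}$.

\smallskip
\noindent\emph{Step 2: a general interval.}
Choose edges $e_1,\dots,e_m$ inside $[1,n]$ such that right clocks on $e_1,\dots,e_m$, in this order, completely sort any coloring of $[1,n]$. Let $E$ be the following event. For each $i\le m$, exactly one clock rings on the edges touching $[1,n]$ during $(\frac{i-1}m,\frac im]$, and it is a right clock on $e_i$. This event has positive probability and is independent of $\mathcal D_{n,T}$.

Suppose that $E$ occurs, and that for every $i$ the evolutions of $A^{-T}$ and $B^{-T}$ agree on $e_i$ at time $\frac{i-1}m$. Then the two orders undergo the same exchanges in $[1,n]$, and both are sorted there at time $1$. So they agreed on $[1,n]$ at time $0$. It follows that
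\[
\PP(E)\,\PP(\mathcal D_{n,T})\le\sum_{i=1}^md\Big(T+\frac{i-1}m\Big)\le m\,d(T),
\]
which proves the bound.

As the events $\mathcal D_{n,T}$ decrease, almost surely they fail for large $T$. By stationarity this gives the last claim for integer $t$. For other $t$, apply it at time $\lfloor t\rfloor$ to a finite union of blocks containing $J$.
\end{proof}

\subsection{The Mallows law}
\begin{proof}[Proof of Theorem \ref{thm.mallows}]
Fix $s<0$. Given the clocks, break the ties in $W_s$ by independent Mallows orders on the convoys, and call the resulting refinement $\beta$. We claim that, given $W_0$, the order $\Phi_{s,0}\beta$ again consists of independent Mallows orders on the convoys.

Condition on $W_s$ and on the times of the clocks in $(s,0]$. Let $J$ be an interval that is a finite union of blocks. Each convoy meets $J$ in consecutive members, so at time $s$ the ties in $J$ are broken by independent Mallows orders. Go through the clocks in $J$ chronologically, and reveal the direction of a clock only if its two sites have different values of $W$. This determines the evolution of $W$ on $J$.

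A revealed clock does not change the left-to-right arrangement within any convoy. An unrevealed clock acts on two consecutive members of one convoy. It places the stronger one on the left or on the right with odds $q:1$. This is a heat-bath step for the Mallows measure, and it preserves that measure. The evolution of $W$ outside $J$ is conditionally independent of everything inside $J$. Since $J$ can be arbitrarily large, the claim follows.

Thus $(W_0,\Phi_{s,0}\beta)$ has the asserted law for every $s$. By Proposition \ref{prop.forget}, $\Phi_{s,0}\beta$ agrees with $\prec_0$ on any given interval with probability tending to one as $s\to-\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.forward}]
By Theorem \ref{thm.symmetry}, the sequence $(X_y(T)/\kappa T)_y$ together with its relative order has the same law as $(Y_{-T,0}(x)/\kappa T)_x$ together with its relative order. By Theorem \ref{thm.speed}, the latter pair converges almost surely to $(2W_0-1,\prec_0)$. Since $X_y(T)/\kappa T\to U_y$, the claim follows from Theorem \ref{thm.mallows}.
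\end{proof}

\begin{lemma}\label{lem.type}
Almost surely, for every $t$ and every member $x$ of a convoy of $W_t$, all but finitely many members to the right of $x$ are stronger than $x$ in $\prec_t$, and all but finitely many members to the left are weaker. The restriction of $\prec_t$ to each convoy is isomorphic to the usual order on $\Z$.
\end{lemma}

\begin{proof}
In a Mallows order on a finite set, the number of elements weaker than the leftmost one equals $k$ with probability proportional to $q^k$, for $k$ in its range. Apply this to $x$ and the next $n$ members of its convoy, and let $n\to\infty$. By Theorem \ref{thm.mallows}, only finitely many members to the right of $x$ are weaker than $x$. The statement about the left is symmetric.

It follows that only finitely many members lie between any two given ones in the order. By Lemma \ref{lem.size} there is neither a strongest nor a weakest member. So the order is isomorphic to $\Z$.

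This proves the lemma at integer times. The properties persist at the other times, because $\Phi_{s,t}$ moves particles only within finite blocks.
\end{proof}

\section{Eternal solutions and their basins of attraction}\label{sec.class}
In this section we work on the event of probability one on which the almost sure statements above hold. No further randomness is used, so the conclusions hold for all solutions at once.

\begin{proof}[Proof of Theorem \ref{thm.class}]
(1) Let $\eta$ be an eternal solution. Letting $s\to-\infty$ in Lemma \ref{lem.wedge}(1), we obtain
\begin{equation}\label{eq.compatible}
x<x',\quad x'\prec_tx,\quad\eta_t(x)=1\qquad\Longrightarrow\qquad\eta_t(x')=1.
\end{equation}
Let $I_t(x)$ be the smallest initial segment of $\prec_t$ containing all particles of $\eta_t$ in $(-\infty,x]$. It is nondecreasing in $x$, and \eqref{eq.compatible} shows that $\eta_t(x)=\1\{x\in I_t(x)\}$.

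Define
\[
\rho_+=\sup\{W_t(x):\eta_t(x)=1\},\qquad\rho_-=\inf\{W_t(x):\eta_t(x)=0\},
\]
with $\sup\emptyset=0$ and $\inf\emptyset=1$. Then $\eta_t^{\rho_--}\le\eta_t\le\eta_t^{\rho_++}$, and $\rho_-\le\rho_+$ because $\Xi$ is dense. If $x$ is occupied, then \eqref{eq.compatible} gives $\eta_t\ge\1\{W_t<W_t(x)\}$ to the right of $x$. By Lemma \ref{lem.density}, the right density of $\eta_t$ therefore exists and equals $\rho_+$. If $x$ is empty, then \eqref{eq.compatible} gives $\eta_t\le\1\{W_t\le W_t(x)\}$ to the left of $x$. So the left density equals $\rho_-$. By Lemma \ref{lem.density}, the two densities do not depend on $t$.

(2) The particles of a cut form an initial segment of a refinement of $W_t$. So the cut lies between $\eta^{\rho-}_t$ and $\eta^{\rho+}_t$ for some $\rho$, and it has density $\rho$.

Conversely, let $\eta$ have density $\rho$. By (1), $\eta^{\rho-}_s\le\eta_s\le\eta^{\rho+}_s$ for every $s$. Define a refinement $\beta_s$ of $W_s$ as follows. Inside each convoy, declare the occupied sites stronger than the empty ones, and break the remaining ties by position. The particles of $\eta_s$ form an initial segment of $\beta_s$. Hence the particles of $\eta_t$ form an initial segment of $\Phi_{s,t}\beta_s$. By Proposition \ref{prop.forget}, this order agrees with $\prec_t$ on any given finite interval once $s$ is sufficiently negative. So $\eta$ is a cut.

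(3) If $\rho\notin\Xi$, then $\eta^{\rho-}=\eta^{\rho+}$, and the claim follows from (1).

(4) The motion of the colors defines isomorphisms between the ordered sets $(\Z,\prec_t)$, and these carry each initial segment to its evolution. So the cuts are in bijection with the initial segments of $\prec_0$. A cut of density $\rho$ contains every site with $W_0<\rho$ and no site with $W_0>\rho$. It is therefore specified by an arbitrary initial segment of the convoy $\{W_0=\rho\}$.

By Lemma \ref{lem.type}, these segments are the empty set, the whole convoy, and a doubly infinite chain in which each term adds one member to the previous one. The behavior far to the left and far to the right is the first assertion of that lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.attract}]
A subsequential limit $\eta$ is an eternal solution by Remark \ref{rem.blocks}. We pass to the corresponding subsequence. Let $h_n$ be the evolution of $f_n$ from time $-T_n$ to time $0$. By Proposition \ref{prop.hopf},
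\[
h_n(\lfloor T_nz\rfloor)/T_n\to F(z),\qquad|z|\le1,
\]
with $F$ as in \eqref{eq.F}. Fix a site $x$ and put $y_n=Y_{-T_n,0}(x)$. By Theorem \ref{thm.speed}, $y_n/T_n\to u=\kappa(2W_0(x)-1)$.

If $\eta_0(x)=1$, then $x$ is occupied in $\Phi_{-T_n,0}\zeta_n$ for large $n$. Lemma \ref{lem.wedge}(2) and \eqref{eq.shape} show that $F(z)-g(z-u)$ is nondecreasing on $[0,1]$. Hence
\[
F'(0+)\ge g'(-u)=2W_0(x)-1,
\]
that is, $W_0(x)\le r_+$. If $\eta_0(x)=0$, then Lemma \ref{lem.wedge}(3) gives $W_0(x)\ge r_-$ in the same way. Thus $\eta_0^{r_--}\le\eta_0\le\eta_0^{r_++}$, and so $r_-\le\rho_-\le\rho_+\le r_+$. By Theorem \ref{thm.class}(1), the same two-sided bound holds at all times.

If $r_-=r_+=\rho$, every subsequential limit has density $\rho$, and Theorem \ref{thm.class} applies. For $\rho\notin\Xi$ the limit is unique, which gives (1) by compactness.

It remains to show that every cut $\eta$ of density $\rho\in\Xi$ arises. Take $T_n=n$ and $\zeta_n=\eta_{-n}$, with $f_n(0)=0$. For rational $\rho'$, the configuration $\eta^{\rho'+}_{-n}$ is Bernoulli$(\rho')$ by \eqref{eq.bernoulli}. By Hoeffding's inequality and the Borel--Cantelli lemma, its rescaled height function converges almost surely to $(2\rho'-1)u$. We include these countably many events in our event of probability one. Comparing $\zeta_n$ with these configurations, for rational $\rho'$ on either side of $\rho$, gives $f(u)=(2\rho-1)u$. For this $f$ we have $r_-=r_+=\rho$.
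\end{proof}

\section{The proof of Proposition \ref{prop.hopf}}\label{sec.hopf}
The lower bound will follow from monotonicity. For the upper bound we approximate the initial data by a maximum of finitely many wedges, and show that the evolution almost commutes with this maximum. We use the following weak form of a known tail estimate.

\begin{theorem}[\cite{ACG}, Proposition B.1]\label{thm.tail}
Let $\delta\in(0,1)$ and $k\ge1$. Uniformly in $|x|\le(1-\delta)\kappa T$,
\[
\PP\big(|H(0,0;x,T)-Tg(x/T)|>\delta T\big)=O(T^{-k}).
\]
\end{theorem}

The function $H(0,0;\cdot,T)$ is $1$-Lipschitz and at most $-|\cdot|$. So the bound at $|x|=\lfloor(1-\delta)\kappa T\rfloor$ controls all larger $|x|$, with error $O(\delta T)$. By a union bound and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{eq.integer}
\max_{|x|,|y|\le11T}\big|H(y,-T;x,0)-Tg((x-y)/T)\big|=o(T)
\end{equation}
as $T\to\infty$ along the integers.

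\begin{lemma}\label{lem.max}
Let $f_1,f_2$ be height functions such that $f_2-f_1$ is even, nondecreasing and bounded. Let $h_1,h_2,h$ be the evolutions of $f_1$, $f_2$ and $\max\{f_1,f_2\}$ over a fixed time interval. Then
\[
\PP\Big(\sup_x\big(h(x)-\max\{h_1(x),h_2(x)\}\big)\ge2k\Big)\le Cq^{k/2},\qquad k\ge1.
\]
\end{lemma}

\begin{proof}
We may assume that $f_2-f_1$ changes sign. The configurations of $f_1$ and $f_2$ are ordered and differ at finitely many sites. The configuration of the maximum lies between them. It is therefore described by labels in $\{0,1\}$ on the discrepancies, and initially all labels $0$ are to the left of all labels $1$.

Let $N$ be the number of pairs of discrepancies with a label $1$ to the left of a label $0$. The difference $h(x)-\max\{h_1(x),h_2(x)\}$ is twice the smaller of two numbers: the number of labels $1$ in $(-\infty,x]$, and the number of labels $0$ in $(x,\infty)$. So it is at most $2N$.

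Condition on the times of the clocks and on the evolutions of $f_1$ and $f_2$. The sequence of labels changes only at clocks on an edge joining two discrepancies. The directions of these clocks remain independent. Each of them is a heat-bath step for the measure proportional to $q^N$, and these steps are monotone for the height function of the labels. The labels start from the lowest state, so $N$ is stochastically smaller than under that measure.

The number of label sequences with $N=j$ is at most the number $p(j)$ of partitions of $j$. Hence
\[
\PP(N\ge k)\le\sum_{j\ge k}p(j)q^j\le q^{k/2}\prod_{i\ge1}(1-q^{i/2})^{-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.hopf}]
We may assume that $f(0)=0$. The maximum over $y$ in the proposition is attained for some $|y-x|\le\kappa T+1$.

We first reduce to integer $T$. Almost surely, the largest number of clocks on a single edge in $[-11T,11T]$ during $[-T,-\lfloor T\rfloor]$ is $o(T)$. So evolving over this time interval changes every $f$ by $o(T)$ on $[-10T,10T]$, uniformly in $f$. From now on $T$ is an integer.

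Since $f\ge f(y)-|\cdot-y|$, monotonicity gives
\[
h^{f,T}(x)\ge f(y)+H(y,-T;x,0)
\]
for every $y$. The lower bound follows from \eqref{eq.integer}.

For the upper bound, note that the values of $f$ outside $[-10T,10T]$ can affect $h^{f,T}$ on $[-T,T]$ only through a chronological chain of at least $9T-2$ clocks on successive edges. Each edge rings at rate at most $2$, so such a chain has exponentially small probability. Almost surely there is none for large $T$.

Fix $\delta>0$. Choose points $y_1<\dots<y_K$ in $[-10T,10T]$, with $K$ depending only on $\delta$, such that every site of this interval is within $\delta T$ of one of them. Choose integers $c_i\equiv y_i\pmod2$ with $0\le c_i-f(y_i)-2\delta T\le2$. Then
\[
f\le\bar f:=\max_{i\le K}\big(c_i-|\cdot-y_i|\big)\qquad\text{on }[-10T,10T].
\]
Hence $h^{f,T}\le h^{\bar f,T}$ on $[-T,T]$ for large $T$, for all $f$ at once.

The $(j+1)$-st wedge minus the maximum of the first $j$ wedges is even, nondecreasing and bounded. Applying Lemma \ref{lem.max} $K-1$ times gives
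\begin{equation}\label{eq.wedges}
h^{\bar f,T}\le\max_{i\le K}\big(c_i+H(y_i,-T;\cdot,0)\big)+\delta T,
\end{equation}
except on an event whose probability is exponentially small in $T$, uniformly in the $c_i$. As $f$ varies, the vector $(c_i)$ takes only $O(T^K)$ values. By the Borel--Cantelli lemma, almost surely \eqref{eq.wedges} holds for all of them once $T$ is large. With \eqref{eq.integer} we conclude that
\[
h^{f,T}(x)\le\max_{y\in\Z}\Big(f(y)+Tg\Big(\frac{x-y}T\Big)\Big)+3\delta T+o(T),
\]
uniformly in $f$ and in $|x|\le T$. Letting $\delta\to0$ along a sequence completes the proof.
\end{proof}

\end{document}
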